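\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\VP}{\mathsf{VP}}
\newcommand{\VNP}{\mathsf{VNP}}
\DeclareMathOperator{\maxrank}{max-rank}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{A Barrier for Constant-Depth Algebraic Natural Proofs via MaxRank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kumar, Maheshwari and Sarma measured non-multilinear polynomials by the largest rank that a coefficient matrix with polynomial entries attains under substitution. We apply a shifted rank measure, likewise maximized over substitutions, to the equations that certify circuit lower bounds. Over fields of characteristic zero, and with no unproven assumption, we obtain the following.
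\begin{itemize}
\item Our main result is that there are no constant-depth algebraic natural proofs against $\VP$. For all constants $\Delta$ and $k$, the coefficient vectors of $n$-variate read-once oblivious branching programs of some polynomial width form a hitting set for circuits of product-depth $\Delta$ and size $2^{n^k}$.
\item Every nonzero equation for such programs of width $w$ needs product-depth-$\Delta$ circuits of size $2^{\Omega(w^{\gamma})}$, where $\gamma>0$ depends only on $\Delta$. This is optimal up to the value of $\gamma$.
\item Up to affine substitutions and limits, every such equation computes a power of $1+f$, for every $f$ that has a branching program with $w$ inner vertices.
\item There is no polynomial for which a superpolynomial lower bound against these programs has short constant-depth proofs in the geometric Ideal Proof System.
\end{itemize}
\end{abstract}

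\section{Introduction}\label{sec:intro}

Many lower bounds for arithmetic circuits follow one pattern. One finds a nonzero polynomial $P$, whose variables are the $N$ coefficients of an input polynomial, that vanishes whenever the input is easy to compute. Such a $P$ is called an \emph{equation} for the class of easy polynomials. In Nisan's lower bound for branching programs~\cite{Nis91}, for example, $P$ is a minor of a coefficient matrix. Forbes, Shpilka and Volk~\cite{FSV18} and Grochow, Kumar, Saks and Saraf~\cite{GKSS17} call an equation of complexity $\mathrm{poly}(N)$ an \emph{algebraic natural proof}, and they ask whether $\VP$ has such proofs. A class $\mathcal D$ of circuits contains no equation for $\VP$ exactly when the coefficient vectors of easy polynomials hit $\mathcal D$, that is, when $\mathcal D$ has a \emph{succinct hitting set}.

In the Boolean setting, the natural proofs barrier is conditional for general circuits but unconditional for constant depth~\cite{RR97}. The algebraic counterpart of the constant-depth statement has remained open. Succinct hitting sets were constructed in~\cite{FSV18} for several restricted classes, including sparse polynomials, depth-$3$ circuits of constant top fan-in, and bounded-depth formulas in which each variable occurs a bounded number of times. To our knowledge, none was known even for general depth-$3$ circuits.

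We settle the question for every constant depth. Our measure resembles, and takes its name from, the \emph{max-rank} of Kumar, Maheshwari and Sarma~\cite{KMS13}. To handle gates that are not multilinear, they let the entries of a coefficient matrix be polynomials and take the largest rank under substitution. This rank can be controlled under multiplication even when the factors share variables. We apply our measure to the equation $P$ itself. The entries of our matrix are polynomials in the parameters of an affine substitution into $P$. Taking the maximum lets us use a generic substitution to analyze a circuit for $P$, and a very special one to exploit the vanishing of $P$.

The barrier already holds against read-once oblivious algebraic branching programs (ROABPs), a small subclass of $\VP$.

\begin{theorem}[Main Result]\label{thm:main}
Let $\F$ have characteristic zero. For all positive integers $\Delta$ and $k$ there is a constant $c$ such that the following holds for all large $n$ and all $m\ge2$. Let $P$ be a nonzero polynomial in the coefficients of $n$-variate polynomials of individual degree less than $m$. If $P$ has a circuit of product-depth $\Delta$ and size at most $2^{n^k}$, then $P$ is nonzero on the coefficient vector of some ROABP of width $n^c$. In particular, there is no constant-depth algebraic natural proof against $\VP$.
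\end{theorem}

The closest earlier result is due to Andrews and Forbes~\cite{AF22}. They showed that every nonzero polynomial that vanishes on low-rank matrices can simulate a small branching program. With the lower bounds of Limaye, Srinivasan and Tavenas~\cite{LST21}, this gave generators of seed length $N^{\epsilon}$ for constant-depth circuits on $N$ variables. In the present setting $N$ is exponential in $n$, while a succinct generator must have seed length $\mathrm{poly}(n)$, and its outputs must be the coefficients of a small circuit.

In other directions, Kumar, Ramya, Saptharishi and Tengse~\cite{KRST22} ruled out efficient equations for $\VNP$, assuming that the permanent is exponentially hard. Chatterjee et al.~\cite{CKRST20} showed that efficient equations do exist if only polynomials with small integer coefficients are considered. The recently announced separations of $\VP$ from $\VNP$~\cite{Cla26,OAI26b} give quasi-polynomial lower bounds (see the account in~\cite{Raz26}). They do not yield Theorem~\ref{thm:main} by the argument below, which needs exponential hardness of a polynomial inside $\VP$.

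Theorem~\ref{thm:main} follows from a bound that depends only on the width.

\begin{theorem}\label{thm:width}
Let $\F$ have characteristic zero, fix $\Delta\ge1$, and put $\gamma=1/(2\cdot21^{\Delta})$. Every circuit of product-depth $\Delta$ that computes a nonzero equation for ROABPs of width $w$ has size $2^{\Omega(w^\gamma)}$. This remains true if the circuit may use gates that compute arbitrary polynomials of at most $w^\gamma/2$ inputs.
\end{theorem}

Nisan's minors give equations of product-depth $\Delta$ and size $2^{O(w^{1/\Delta}\log w)}$, so only the exponent $\gamma$ can be improved. These minors also show that ROABPs cannot give a barrier against equations of unrestricted depth. That question, for $\VP$, remains open.

Our next result explains why determinants keep appearing in such equations. It is not specific to constant depth. Informally, a \emph{closed class} is one that is preserved by scaling, affine substitutions and limits (see Section~\ref{sec:prelims}).

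\begin{theorem}\label{thm:closed}
Let $\F$ be algebraically closed, and let $\mathcal C$ be a closed class that contains a nonzero equation for ROABPs of width $w$. If $f$ has a branching program with at most $w$ inner vertices, then $\mathcal C$ contains $(1+f)^e$ for some $e\ge1$.
\end{theorem}

Several ingredients are borrowed. The shift in our matrix is the differentiation--multiplication operator from OpenAI's lower bound for homogeneous depth-five circuits~\cite{OAI26a}. That paper is also the source of the idea of bounding its rank from above by a small intermediate space and from below by two trace moments. Weights in the ratio $\sqrt2$ come from~\cite{LST21}, and the treatment of inhomogeneous products by Newton's identities comes from~\cite{SW01,LST21}. Together these give the exponential hardness that we use as a tool, and we prove it in the form we need. Lemma~\ref{l:minors} is the reduction of~\cite{AF22}, for which we include a short proof. Lemma~\ref{l:hybrid} is a hybrid argument in the style of~\cite{GGM86,KI04}. What we claim as new is the barrier and the reduction behind it.

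Section~\ref{sec:prelims} defines the models. Section~\ref{sec:tool} introduces the matrix and proves its properties. Section~\ref{sec:closed} proves Theorem~\ref{thm:closed}, and Section~\ref{sec:depth} proves Theorem~\ref{thm:width}. Section~\ref{sec:natural} derives Theorem~\ref{thm:main} and a lower bound in proof complexity. One moment calculation is placed in Appendix~\ref{app:moments}.

\section{Preliminaries}\label{sec:prelims}

An \emph{arithmetic circuit} is a directed acyclic graph whose input gates are variables or field elements. A sum gate computes a linear combination of its inputs, and a product gate computes their product. Fan-in is unbounded and inputs may be repeated. When stated, we also allow \emph{$\Gamma$-local gates}, which compute an arbitrary polynomial of at most $\Gamma$ inputs. The \emph{size} is the number of gates. The \emph{product-depth} of a gate is the largest number of product gates and local gates on a path ending at it.

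An \emph{algebraic branching program} (ABP) is a directed acyclic graph with a source, a sink and affine forms on its edges. It computes the sum, over all paths from the source to the sink, of the product of the edge labels. The remaining vertices are called \emph{inner}, and we require every edge to meet an inner vertex. If there are at most $w$ inner vertices, then ordering them topologically and padding with isolated vertices gives
\begin{equation}\label{eq:abp}
 f=\mathbf c^{T}(I-E)^{-1}\mathbf b .
\end{equation}
Here $E$ is a strictly lower triangular $w\times w$ matrix, and the entries of $E$, $\mathbf b$ and $\mathbf c$ are affine forms.

We identify a polynomial $\sum_\alpha T_\alpha x^\alpha$ in $n$ variables, of individual degree less than $m$, with its coefficient vector $T$. This vector is indexed by $\alpha\in\{0,\dots,m-1\}^n$.

\begin{definition}
The polynomial with coefficient vector $T$ has an \emph{ROABP of width $w$} if there are vectors $u,v\in\F^w$ and $w\times w$ matrices $B_{i,k}$ such that
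\[
 T_\alpha=u^{T}B_{1,\alpha_1}B_{2,\alpha_2}\cdots B_{n,\alpha_n}v\qquad\text{for all }\alpha .
\]
A polynomial $P(T)$ is an \emph{equation for width $w$} if it vanishes on all such vectors.
\end{definition}

Over an infinite field, $P$ is an equation exactly when substituting the displayed expressions for the $T_\alpha$ gives the zero polynomial. Hence it remains an equation over every extension field. From now on we assume that $\F$ is algebraically closed. Outside Section~\ref{sec:closed}, it also has characteristic zero.

\begin{definition}
Let $\delta=\delta(n)$ be polynomially bounded, and let $N=\binom{n+\delta}{n}$. A \emph{constant-depth algebraic natural proof against $\VP$} is a family $(P_n)$ of nonzero polynomials in the $N$ coefficients of $n$-variate polynomials of degree at most $\delta$, with two properties.
\begin{itemize}
\item The $P_n$ have circuits of constant product-depth and size $\mathrm{poly}(N)$.
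\item For every $c$ and all large $n$, $P_n$ vanishes on all polynomials of degree at most $\delta$ that have circuits of size $n^c$.
\end{itemize}
\end{definition}

\begin{definition}
A class $\mathcal C$ of polynomials over $\F$ is \emph{closed} if it has the following properties.
\begin{itemize}
\item It is preserved by multiplication by scalars.
\item It is preserved by substituting affine forms for the variables.
\item For every finite set of variables and every degree bound, its members form a Zariski closed subset of the corresponding space of polynomials.
\end{itemize}
\end{definition}

\section{The Shifted Coefficient Matrix \& Properties}\label{sec:tool}

Fix an integer $d\ge3$. Put $A=10d^2$ and $\lambda=2^{\sqrt2}$, and take disjoint sets of variables $Y$ and $Z$ with
\[
 |Y|=1+\lceil(\lambda-1)A\rceil,\qquad |Z|=1+A .
\]
For a polynomial or power series $g$ in $Y\cup Z$, let $g_{i,j}$ be its part of degree $i$ in $Y$ and degree $j$ in $Z$. We call $g_{i,j}$ a \emph{component} of $g$. It has \emph{bidegree} $(i,j)$, degree $i+j$, and \emph{weight}
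\[
 \wt(i,j)=j-\sqrt2\,i .
\]
A polynomial with a single component is \emph{bihomogeneous}.

For $0\le i,j\le d$, let $H(i,j)$ be the space of polynomials of bidegree $(A-i,A+j)$. Let $D(i,j)$ be its dimension, and write $D=D(0,0)$. The operator $g(\partial_Y,Z)$ is obtained from $g$ by replacing each $y\in Y$ by $\partial/\partial y$ and each $z\in Z$ by multiplication by $z$. These operators commute, so $g\mapsto g(\partial_Y,Z)$ is a ring homomorphism. A polynomial of bidegree $(i,j)$ maps $H(i',j')$ into $H(i'+i,j'+j)$.

Define a walk $(i_t,j_t)$, for $0\le t\le d$, that starts at $(0,0)$. At each step it increases $j$ by one if the current weight is at most $0$, and increases $i$ by one otherwise. By induction,
\begin{equation}\label{eq:walk}
 -\sqrt2<\wt(i_t,j_t)\le1\qquad\text{for all }t .
\end{equation}
Let $(a,b)=(i_d,j_d)$, so that $a+b=d$.

\begin{definition}[Shifted Coefficient Matrix]
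For $g\in\F[Y,Z]$, let $L_g$ be the matrix of the map
\[
 g_{a,b}(\partial_Y,Z):H(0,0)\longrightarrow H(a,b)
\]
in the monomial bases. Let $P\in\F[X]$, where $X$ is any finite set of variables. Let $\sigma$ replace each $x\in X$ by an affine form in $Y\cup Z$ with indeterminate coefficients. The \emph{shifted coefficient matrix} of $P$ is $M_P=L_{P\circ\sigma}$, whose entries are polynomials in these coefficients. We define
\[
 \maxrank(P)=\max_\sigma\ \rank(L_{P\circ\sigma}),
\]
where the maximum is over all assignments of field elements to the coefficients of $\sigma$.
\end{definition}

If the domain consisted instead of the polynomials of bidegree $(a,0)$, then $L_g$ would be the ordinary coefficient matrix of $g_{a,b}$, up to factorials. The shift by $A$ makes the dimensions almost exactly exponential in the weight.

\begin{proposition}\label{p:dim}
For $0\le i,j\le d$, we have $\ \frac12\,2^{\wt(i,j)}D\le D(i,j)\le2^{\wt(i,j)}D$.
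\end{proposition}
\begin{proof}
In $v$ variables, the ratio between the numbers of monomials of degrees $k$ and $k-1$ is $(k+v-1)/k$. For $v=|Y|$ and $A-d<k\le A$, this ratio is at least $\lambda$ and at most
\[
 \frac{\lambda A+1}{A-d}\le\lambda\Big(1+\frac{2}{9d}\Big).
\]
For $v=|Z|$ and $A<k\le A+d$, it is at most $2$ and at least $2A/(A+d)=2/(1+\frac1{10d})$. Multiplying these estimates shows that $D(i,j)/D$ lies between $e^{-2/9-1/10}\lambda^{-i}2^j$ and $\lambda^{-i}2^j$. Finally, $e^{-2/9-1/10}>1/2$.
\end{proof}

\begin{proposition}\label{p:closed}
For every $R$, the polynomials of max-rank at most $R$ form a closed class. For each $P$, the substitutions that attain $\maxrank(P)$ form a nonempty Zariski open set.
\end{proposition}
\begin{proof}
Multiplication by a scalar cannot increase a rank, and a composition of affine substitutions is affine. For fixed $\sigma$, the entries of $L_{P\circ\sigma}$ are linear in the coefficients of $P$. Thus $\rank(L_{P\circ\sigma})\le R$ is a closed condition on $P$, and so is the conjunction of these conditions over all $\sigma$. For fixed $P$, the maximum is attained exactly where some minor of $M_P$ of order $\maxrank(P)$ is nonzero.
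\end{proof}

The next proposition bounds the rank of a product from one factor alone. As in~\cite{KMS13}, the factors may share variables.

\begin{proposition}\label{p:multiple}
Let $G$ be bihomogeneous, with weight of absolute value at least $\theta$. Then $\rank(L_{Gh})\le2^{1-\theta}D$ for every $h\in\F[Y,Z]$.
\end{proposition}
\begin{proof}
Let $G$ have bidegree $(i,j)$. If $i>a$ or $j>b$, then $L_{Gh}=0$. Otherwise $(Gh)_{a,b}=G\,h_{a-i,b-j}$. The two factors can be applied in either order, so the map factors through both $H(i,j)$ and $H(a-i,b-j)$. If $\wt(i,j)\le-\theta$, apply Proposition~\ref{p:dim} to the first space. If $\wt(i,j)\ge\theta$, then $\wt(a-i,b-j)\le1-\theta$ by~\eqref{eq:walk}, and we apply it to the second.
\end{proof}

\begin{corollary}\label{c:powers}
Let $\Gamma$ be a positive integer, and let $Q_1,\dots,Q_K$ be bihomogeneous polynomials of positive degree. Let $I$ be the ideal generated by the powers $Q_s^{\Gamma\deg Q_s}$. If $g_{a,b}\in I$, then $\rank(L_g)\le K\,2^{1-\Gamma/2}D$.
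\end{corollary}
\begin{proof}
Let $Q_s$ have bidegree $(i,j)$ and degree $t=i+j$. Since $j^2-2i^2$ is a nonzero integer,
\[
 |\wt(i,j)|=\frac{|j^2-2i^2|}{j+\sqrt2\,i}\ge\frac1{2t}.
\]
So the weight of $Q_s^{\Gamma t}$ has absolute value at least $\Gamma/2$. The polynomial $g_{a,b}$ is a sum of $K$ multiples of such powers. The claim follows from Proposition~\ref{p:multiple} and the subadditivity of rank.
\end{proof}

\subsection*{A Branching Program of Large Rank}

By Proposition~\ref{p:dim}, every $L_g$ has at most $2D$ rows and exactly $D$ columns. A small branching program comes within a polynomial factor of full rank.

\begin{lemma}\label{l:abp}
There is a polynomial $f\in\mathbb Q[Y,Z]$ of bidegree $(a,b)$, computed by an ABP with at most $6d^2$ inner vertices, such that $\rank(L_f)\ge D/(78d^2)$.
\end{lemma}

The polynomial $f$ is an entry of a product of random matrices of linear forms. The proof is given in Appendix~\ref{app:moments}.

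\section{Lower Bounds against Equations in Closed Classes}\label{sec:closed}

We first reduce an equation for ROABPs to an equation for matrices of low rank. Only one linear substitution is needed, however large $n$ is. This is why the argument loses nothing in depth.

\begin{lemma}\label{l:hybrid}
Let $P$ be a nonzero equation for width $w$. There is a linear substitution that turns $P$ into a nonzero polynomial $P'(U)$ in the entries of a matrix $U$, such that $P'$ vanishes on all matrices of rank at most $w$.
\end{lemma}
\begin{proof}
For $0\le j\le n$, let $\mathcal T_j$ be the set of vectors of the form
\[
 T_\alpha=u^TB_{1,\alpha_1}\cdots B_{j,\alpha_j}\,R(\alpha_{j+1},\dots,\alpha_n),
\]
where $R$ is an arbitrary function with values in $\F^w$. The set $\mathcal T_0$ is the whole space, and $\mathcal T_n$ is the set of coefficient vectors of ROABPs of width $w$. Hence there is a $j\ge1$ such that $P$ vanishes on $\mathcal T_j$ but not on $\mathcal T_{j-1}$.

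Choose a point of $\mathcal T_{j-1}$ at which $P$ is nonzero. Keep its vector $u$ and its matrices $B_{i,k}$, for $i<j$, as constants, and treat the values of $R$ as variables. Arrange these variables in a $wm\times m^{n-j}$ matrix $U$, by setting
\[
 U\big[(p,\alpha_j),(\alpha_{j+1},\dots,\alpha_n)\big]=R(\alpha_j,\dots,\alpha_n)_p .
\]
Each $T_\alpha$ is now a linear form in $U$, and the resulting polynomial $P'(U)$ is nonzero.

Suppose that $U$ has rank at most $w$. Write $U=BU'$, where $B$ has $w$ columns. Split $B$ into $m$ blocks $B_{j,0},\dots,B_{j,m-1}$ of size $w\times w$, and let $R'(\alpha_{j+1},\dots,\alpha_n)$ denote the columns of $U'$. Then
\[
 R(\alpha_j,\dots,\alpha_n)=B_{j,\alpha_j}R'(\alpha_{j+1},\dots,\alpha_n).
\]
So the corresponding vector $T$ lies in $\mathcal T_j$, and $P'(U)=0$.
\end{proof}

Write $\pi_i(U)$ for the leading principal minor of $U$ of order $i$, with $\pi_0=1$.

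\begin{lemma}[after Andrews and Forbes~\cite{AF22}]\label{l:minors}
Suppose that a closed class $\mathcal C$ contains a nonzero polynomial $P'(U)$ that vanishes on all matrices of rank at most $w$. Then $\mathcal C$ contains a product $\prod_i\pi_i(U)^{e_i}$ in which $e_i>0$ for some $i>w$.
\end{lemma}
\begin{proof}
Let $U$ have size $p\times q$, and let $k=\min(p,q)$. Since $P'\ne0$, we have $k>w$. Consider the polynomials in $\mathcal C\cap\F[U]$ that have degree at most $\deg P'$ and vanish on all matrices of rank at most $w$. They form a nonzero Zariski closed cone. The cone is stable under the substitutions $U\mapsto VUV'$, where $V$ is invertible lower triangular and $V'$ is invertible upper triangular.

Borel's fixed point theorem states that a connected solvable algebraic group acting on a nonempty projective variety has a fixed point~\cite[Theorem~10.4]{Bor91}. Hence the cone contains a nonzero $P_0$ with
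\[
 P_0(VUV')=\chi(V,V')\,P_0(U)
\]
for a character $\chi$. A character is trivial on unipotent matrices.

If $\pi_1(U),\dots,\pi_k(U)$ are all nonzero, Gaussian elimination gives $U=V\Lambda V'$. Here $V$ and $V'$ are unipotent, and $\Lambda$ is the $p\times q$ diagonal matrix with entries $\pi_i(U)/\pi_{i-1}(U)$. So $P_0(U)=P_0(\Lambda)$ on a dense set. The restriction of $P_0$ to diagonal matrices is therefore nonzero. It is an eigenvector of every diagonal scaling, so it is a scalar multiple of a monomial.

It follows that $P_0$ is a nonzero scalar multiple of $\prod_{i\le k}\pi_i^{e_i}$, for some integers $e_i$. The $\pi_i$ are distinct irreducible polynomials, so every $e_i$ is nonnegative. Finally, $P_0$ vanishes on the diagonal matrix with $w$ ones followed by zeros. This forces $e_i>0$ for some $i>w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
By Lemmas~\ref{l:hybrid} and~\ref{l:minors}, $\mathcal C$ contains $\prod_i\pi_i(U)^{e_i}$ with $e:=\sum_{i>w}e_i\ge1$. Write $f$ as in~\eqref{eq:abp}. In the top left corner of $U$, substitute the $(w+1)\times(w+1)$ matrix
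\[
 \begin{pmatrix}I-E&\mathbf b\\-\mathbf c^T&1\end{pmatrix}.
\]
Put ones on the rest of the diagonal and zeros elsewhere. Since $I-E$ is unipotent and triangular, $\pi_i=1$ for $i\le w$. For $i>w$, the Schur complement formula gives $\pi_i=1+\mathbf c^T(I-E)^{-1}\mathbf b=1+f$. The product therefore becomes $(1+f)^e$.
\end{proof}

\section{Lower Bounds against Constant-Depth Equations}\label{sec:depth}

Fix integers $\Delta\ge1$ and $\Gamma\ge2$. Put $\tau_j=\Gamma^{21^j}$, and use the max-rank of Section~\ref{sec:tool} with $d=\tau_\Delta$. We will show that, after a generic substitution, the output of a small circuit satisfies the hypothesis of Corollary~\ref{c:powers}.

Let $I$ be an ideal of $\F[Y,Z]$, and let $u$ be a power series in $Y\cup Z$. We say that $u$ is
\begin{description}
\item[$\tau$-tame] if all its components of degree between $\tau$ and $d$, inclusive, lie in $I$;
\item[covered] if $Q^{\Gamma\deg Q}\in I$ for each nonzero component $Q$ of $u$ of degree between $1$ and $d$.
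\end{description}
Linear combinations of $\tau$-tame series are $\tau$-tame. A $\tau$-tame series is also $\tau'$-tame for all $\tau'\ge\tau$.

\begin{lemma}\label{l:compose}
Let $\tau\ge2$. Let $u_1,\dots,u_k$ be covered, $\tau$-tame series with zero constant term. For every power series $\psi$ in $k$ variables, $\psi(u_1,\dots,u_k)$ is $k\Gamma\tau^4$-tame.
\end{lemma}
\begin{proof}
Consider a component of $\psi(u_1,\dots,u_k)$ of degree $t$, where $k\Gamma\tau^4\le t\le d$. It is a linear combination of products of components of the $u_i$, and each product has degree $t$. If a factor of such a product has degree at least $\tau$, the product lies in $I$ by tameness.

Otherwise the product has more than $k\Gamma\tau^3$ factors. Each $u_i$ has at most $\tau^2$ components of degree less than $\tau$. So some component $Q$ occurs at least $\Gamma\tau\ge\Gamma\deg Q$ times. The product then lies in $I$, because the $u_i$ are covered.
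\end{proof}

\begin{lemma}\label{l:upper}
Suppose that $P$ has a circuit of size $S$ and product-depth $\Delta$, possibly with $\Gamma$-local gates. Then
\[
 \maxrank(P)\le4Sd^2\,2^{-\Gamma/2}D .
\]
\end{lemma}
\begin{proof}
For each gate that computes a nonzero polynomial, the substitutions under which it has a nonzero constant term form a nonempty Zariski open set. By Proposition~\ref{p:closed}, we can choose one substitution $\sigma$ that lies in all these sets and attains $\maxrank(P)$. We identify each gate with the polynomial in $Y\cup Z$ that it computes after this substitution. Every gate $g$ is then either zero or satisfies $g(0)\neq0$.

For each nonzero gate $g$, take the nonzero components $Q$ of degree between $1$ and $d$ of the two series $g$ and $\log(g/g(0))$. Let $I$ be generated by the corresponding powers $Q^{\Gamma\deg Q}$. There are $d(d+3)/2\le d^2$ bidegrees in this range, so $I$ has at most $2Sd^2$ generators. By construction, $g$ and $\log(g/g(0))$ are covered for every nonzero gate $g$.

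We claim that every gate of product-depth $j$ is $\tau_j$-tame. We prove this by induction along the circuit. Zero gates need no argument. An input gate is affine and hence $\tau_0$-tame. The claim for a sum gate follows from the claim for its inputs. For the remaining cases let $\tau=\tau_{j-1}$, so that all inputs of the gate are $\tau$-tame.

Let $g=\prod_sg_s$ be a nonzero product gate of product-depth $j$. Apply Lemma~\ref{l:compose} to $g_s/g_s(0)-1$, with $\psi(t)=\log(1+t)$. It shows that each $\log(g_s/g_s(0))$ is $\Gamma\tau^4$-tame. Therefore
\[
 \log(g/g(0))=\sum_s\log(g_s/g_s(0))
\]
is $\Gamma\tau^4$-tame. This series is also covered. Applying the lemma to it, with $\psi=\exp$, shows that $g$ is $\Gamma^5\tau^{16}$-tame. Since $\Gamma\le\tau$, we have $\Gamma^5\tau^{16}\le\tau^{21}=\tau_j$.

Now let $g$ be a local gate with inputs $g_1,\dots,g_k$, where $k\le\Gamma$. It is a polynomial in the series $g_s-g_s(0)$. By Lemma~\ref{l:compose} it is $\Gamma^2\tau^4$-tame, and $\Gamma^2\tau^4\le\tau_j$. This proves the claim.

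The output gate is $\tau_\Delta$-tame, and $a+b=d=\tau_\Delta$. So $(P\circ\sigma)_{a,b}\in I$. Corollary~\ref{c:powers} with $K=2Sd^2$ completes the proof.
\end{proof}

Equations for ROABPs, on the other hand, have large max-rank.

\begin{lemma}\label{l:lower}
If $w\ge6d^2$, then every nonzero equation $P$ for width $w$ satisfies
\[
 \maxrank(P)\ge D/(78d^2).
\]
\end{lemma}
\begin{proof}
By Proposition~\ref{p:closed}, the polynomials of max-rank at most $\maxrank(P)$ form a closed class, and this class contains $P$. By Theorem~\ref{thm:closed}, it contains $(1+f)^e$, where $f$ is the polynomial of Lemma~\ref{l:abp} and $e\ge1$. The component of $(1+f)^e$ of bidegree $(a,b)$ is $ef$, and $e\ne0$ in $\F$. Using the identity substitution, we get $\maxrank(P)\ge\rank(L_f)\ge D/(78d^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Take $\Gamma=\lfloor(w/6)^\gamma\rfloor$. For large $w$ we have $\Gamma\ge w^\gamma/2\ge2$. Moreover, $d=\Gamma^{21^\Delta}$ satisfies $6d^2\le w$. If a nonzero equation has a circuit of size $S$, then Lemmas~\ref{l:upper} and~\ref{l:lower} give
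\[
 S\ \ge\ \frac{2^{\Gamma/2}}{312\,d^4}\ \ge\ \frac{2^{\Gamma/2}}{9w^2}\ =\ 2^{\Omega(w^\gamma)} .\qedhere
\]
\end{proof}

By Proposition~\ref{p:closed}, the bound of Lemma~\ref{l:upper} passes to Zariski closures. So Theorem~\ref{thm:width} also holds for equations that are only limits of small circuits.

\paragraph{A matching form of upper bound:}
Suppose that $m^{\lfloor n/2\rfloor}>w$. Arrange $T$ as a matrix whose rows are indexed by the first $\lfloor n/2\rfloor$ coordinates of $\alpha$. For an ROABP of width $w$, this matrix has rank at most $w$, so any minor of order $w+1$ is a nonzero equation~\cite{Nis91}. Such a minor has an ABP with $\mathrm{poly}(w)$ vertices and $O(w)$ layers~\cite{MV97}. Cut the layers into $O(w^{1/\Delta})$ blocks, sum over the vertices between the blocks, and recurse. This gives a circuit of product-depth $\Delta$ and size $2^{O(w^{1/\Delta}\log w)}$. In particular, the exponent $c$ in Theorem~\ref{thm:main} must grow at least linearly with $\Delta$.

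\section{Lower Bounds against Natural Proofs and Geometric Refutations}\label{sec:natural}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c=2\cdot21^\Delta(k+1)$. By Theorem~\ref{thm:width}, a nonzero equation for width $n^c$ needs size $2^{\Omega(n^{k+1})}$. For large $n$ this exceeds $2^{n^k}$, which proves the first statement.

Suppose that $(P_n)$ is a constant-depth natural proof against $\VP$, with degree bound $\delta$. Since $N\le(\delta+1)^n$, the size of $P_n$ is at most $2^{n^k}$ for some constant $k$ and all large $n$. Let $c$ be as above, and put $m=\delta+2$. View $P_n$ as a polynomial in all the $T_\alpha$ that ignores the coordinates with $|\alpha|>\delta$. By the first statement, there is an ROABP of width $n^c$ on whose coefficient vector $P_n$ is nonzero.

Delete the monomials of degree greater than $\delta$ from the polynomial that it computes. This does not change the value of $P_n$. The truncated polynomial has an ROABP of width $(\delta+1)n^c$, which keeps track of the degree read so far. It therefore has circuits of polynomial size, and $P_n$ must vanish on it for large $n$. This is a contradiction.
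\end{proof}

The polynomials in our hitting set are easy in several other models too. So the barrier extends to strong lower bounds in those models.

\begin{corollary}
Let $(P_n)$ be nonzero polynomials in the coefficients of $n$-variate polynomials of polynomially bounded degree. Suppose that they have circuits of constant product-depth and size $2^{\mathrm{poly}(n)}$. For every fixed $t\ge1$ and all large $n$, $P_n$ is nonzero on some polynomial that has
\begin{itemize}
\item an ABP of size $\mathrm{poly}(n)$,
\item a formula of size $n^{O(\log n)}$, and
\item a circuit of product-depth $t+1$ and size $n^{O(n^{1/t})}$.
\end{itemize}
\end{corollary}
\begin{proof}
The previous proof supplies an ROABP of polynomial width and degree, which gives the first item. It is an entry of a product of $n$ matrices of univariate polynomials. Halving the product recursively gives the formula. Splitting it recursively into $\lceil n^{1/t}\rceil$ blocks gives the circuit, with one more product layer for the univariate entries.
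\end{proof}

Finally, we state the barrier as a lower bound on the length of proofs, using the connection observed in~\cite{FSV18,GKSS17}. Let $G_\alpha=u^TB_{1,\alpha_1}\cdots B_{n,\alpha_n}v$, where the entries of $u$, $v$ and the $w\times w$ matrices are variables. For a polynomial $h=\sum_\alpha h_\alpha x^\alpha$, the system $\{G_\alpha-h_\alpha=0\}_\alpha$ asserts that $h$ has an ROABP of width $w$. A refutation of this system in the \emph{geometric Ideal Proof System}~\cite{GP18} is a polynomial $C$ such that $C(0)=1$ and $C\big((G_\alpha-h_\alpha)_\alpha\big)$ is identically zero.

\begin{corollary}
Fix $\Delta$, and let $\gamma=1/(2\cdot21^\Delta)$. For every $h$, every geometric refutation of this system needs product-depth-$\Delta$ circuits of size $2^{\Omega(w^\gamma)}$.
\end{corollary}
\begin{proof}
The polynomial $P(T)=C\big((T_\alpha-h_\alpha)_\alpha\big)$ is an equation for width $w$, and it equals $1$ at $T=h$. A circuit of size $S$ for $C$ gives one of size $O(S)$ for $P$, with the same product-depth. Now apply Theorem~\ref{thm:width}.
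\end{proof}

\appendix

\section{Proof of Lemma~\ref{l:abp}}\label{app:moments}

We work over $\mathbb C$ and return to $\mathbb Q$ at the end. Write $H_t=H(i_t,j_t)$ and $D_t=\dim H_t$. By~\eqref{eq:walk} and Proposition~\ref{p:dim},
\begin{equation}\label{eq:Dt}
 D/6\le D_t\le2D .
\end{equation}

\paragraph{One step of the walk.}
Use the inner product in which distinct monomials are orthogonal and the monomial with exponent vector $\beta$ has squared norm $\prod_i\beta_i!$. Multiplication by a variable is then adjoint to differentiation in that variable.

Let $X_t=Y$ if step $t$ of the walk increases $i$, and let $X_t=Z$ otherwise. Each $x\in X_t$ acts as a map from $H_{t-1}$ to $H_t$. On the forms of degree $k$ in $v$ variables, $\sum_xx\partial_x$ is the scalar $k$ and $\sum_x\partial_xx$ is the scalar $k+v$. So we can rescale these maps by a common positive constant to obtain maps $K_x:H_{t-1}\to H_t$ with
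\begin{equation}\label{eq:kraus}
 \sum_{x\in X_t}K_x^*K_x=I,\qquad\sum_{x\in X_t}K_xK_x^*=\frac{D_{t-1}}{D_t}\,I .
\end{equation}
The second constant is determined by comparing traces.

For a Hermitian operator $\eta$ on $H_{t-1}$, put $\Phi(\eta)=\sum_xK_x\eta K_x^*$. Let $\zeta=\Phi(\eta)$. The Cauchy--Schwarz inequality for the Hilbert--Schmidt inner product, together with~\eqref{eq:kraus}, gives
\[
 \tr\zeta^2=\sum_x\langle\zeta K_x,K_x\eta\rangle
 \le\Big(\sum_x\|\zeta K_x\|^2\Big)^{1/2}\Big(\sum_x\|K_x\eta\|^2\Big)^{1/2}
 =\Big(\frac{D_{t-1}}{D_t}\tr\zeta^2\,\tr\eta^2\Big)^{1/2}.
\]
Hence
\begin{equation}\label{eq:contract}
 \tr\Phi(\eta)^2\le\frac{D_{t-1}}{D_t}\tr\eta^2 .
\end{equation}

\paragraph{The random program.}
Let $r=6d$. For each step $t$ and each $x\in X_t$, take an $r\times r$ matrix $G_{t,x}$. All entries are independent centered complex Gaussians of variance $1/r$. Define
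\[
 F_t=\sum_{x\in X_t}G_{t,x}\,x,\qquad
 C_t=\sum_{x\in X_t}G_{t,x}\otimes K_x:\ \mathbb C^r\otimes H_{t-1}\to\mathbb C^r\otimes H_t .
\]
Each entry $f_{pq}$ of $F_d\cdots F_1$ has bidegree $(a,b)$ and has an ABP with $(d-1)r\le6d^2$ inner vertices. Up to a nonzero scalar, $C_d\cdots C_1$ is the $r\times r$ block matrix with blocks $L_{f_{pq}}$.

Let $\rho_0=I/(rD)$ on $\mathbb C^r\otimes H_0$, and let $\rho_t=C_t\rho_{t-1}C_t^*$. View $\rho_t$ as an $r\times r$ block matrix, and let $\eta_t$ be the sum of its diagonal blocks. Since $\E\,C_t^*C_t=I$, we have $\E\tr\rho_t=1$ for all $t$.

\paragraph{Second moments.}
Condition on the first $t-1$ steps. Write $\rho=\rho_{t-1}$, $\rho'=\rho_t$ and $G_x=G_{t,x}$, and put $\varphi=\tr\Phi(\eta_{t-1})^2$. The blocks of $\rho'$ are
\[
 \rho'_{ij}=\sum_{x,x',p,q}(G_x)_{ip}\,\overline{(G_{x'})_{jq}}\;K_x\rho_{pq}K_{x'}^* .
\]
Any four entries of the Gaussian matrices satisfy
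\[
 \E[\xi_1\bar\xi_2\xi_3\bar\xi_4]=\E[\xi_1\bar\xi_2]\,\E[\xi_3\bar\xi_4]+\E[\xi_1\bar\xi_4]\,\E[\xi_3\bar\xi_2].
\]
Apply this to $\tr(\rho'_{ij}\rho'_{kl})$. The first pairing requires $i=j$ and $k=l$, and contributes $\varphi/r^2$. The second requires $i=l$ and $j=k$. By~\eqref{eq:kraus}, it contributes
\[
 \frac1{r^2}\sum_{x,x',p,q}\tr\big(K_x\rho_{pq}K_{x'}^*K_{x'}\rho_{qp}K_x^*\big)=\frac{\tr\rho^2}{r^2}.
\]
Now $\tr\rho_t^2=\sum_{i,j}\tr(\rho'_{ij}\rho'_{ji})$ and $\tr\eta_t^2=\sum_{i,k}\tr(\rho'_{ii}\rho'_{kk})$. So the conditional expectations are
\begin{equation}\label{eq:moments}
 \E\tr\rho_t^2=\tr\rho_{t-1}^2+\frac{\varphi}{r},\qquad
 \E\tr\eta_t^2=\varphi+\frac{\tr\rho_{t-1}^2}{r}.
\end{equation}

Taking expectations over all the steps, define
\[
 \mu_t=rD\;\E\tr\rho_t^2,\qquad \nu_t=D_t\;\E\tr\eta_t^2 .
\]
Then $\mu_0=\nu_0=1$. By~\eqref{eq:contract}, we have $\E\varphi\le\nu_{t-1}/D_t$. Hence~\eqref{eq:Dt} and~\eqref{eq:moments} give
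\[
 \mu_t\le\mu_{t-1}+6\nu_{t-1},\qquad \nu_t\le\nu_{t-1}+\frac{2\mu_{t-1}}{r^2}.
\]
We claim that $\mu_t\le1+12t$ and $\nu_t\le2$ for all $t\le d$. If both hold before step $t$, the first recurrence gives the bound on $\mu_t$. Summing the second gives
\[
 \nu_t\le1+d\cdot\frac{2\cdot13d}{36d^2}<2 .
\]
In particular, $\mu_d\le13d$.

\paragraph{From moments to rank.}
Let $R$ be the largest possible rank of $C_d\cdots C_1$. The operator $\rho_d$ is positive semidefinite and has rank at most $R$, so $\tr\rho_d\le(R\tr\rho_d^2)^{1/2}$. Taking expectations and using the concavity of the square root, we get $1\le R\;\E\tr\rho_d^2$. Thus $R\ge rD/(13d)$.

For a choice of matrices that attains $R$, one of the $r^2$ blocks satisfies
\[
 \rank(L_{f_{pq}})\ge\frac{D}{13dr}=\frac{D}{78d^2}.
\]
The minors of $L_{f_{pq}}$ are polynomials with integer coefficients in the entries of the $G_{t,x}$. A minor that is nonzero at a complex point is also nonzero at some rational point. The corresponding $f=f_{pq}$ has rational coefficients, and its rank is the same over every field of characteristic zero. \qed

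\end{document}
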